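\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{cnjctr}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\fc}{\mathfrak c}
\begin{document}
\title{Many primes in almost all admissible tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Maynard--Tao theorem finds about $\frac14\log k$ primes in infinitely many translates of any admissible $k$-tuple. We show that for almost all admissible $k$-tuples this can be raised to $3k/10$, and to $k/2$ on the Elliott--Halberstam conjecture. It follows that every large admissible set has a subset of relative size $3/10-o(1)$ in which almost all $m$-tuples satisfy the prime $m$-tuples conjecture. We also show that an interval of length $X=e^{3.81m}$ holds $X^{m-O(\log m)}$ different patterns of $m$ primes, each occurring infinitely often. Finally, either $\liminf_n(p_{n+m}-p_n)\le e^{3.36m}$ for infinitely many $m$, or almost every even number is infinitely often a difference of two primes.
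\end{abstract}
\maketitle

\section{Introduction}
A finite set of integers is \emph{admissible} if it omits a residue class modulo each prime. Following \cite{GKKL}, we call it a \emph{Dickson set} if infinitely many of its translates consist entirely of primes. The central problem about these sets is the following.

\begin{cnjctr}[Prime $k$-tuples conjecture]
Every admissible set is a Dickson set.
\end{cnjctr}

Progress can be measured by the size of the largest Dickson subset of $\cH$, which is
\[
\varrho(\cH)=\limsup_{n\to\infty}\#\{h\in\cH:n+h\text{ is prime}\}.
\]
Building on the work of Goldston, Pintz and Y\i ld\i r\i m \cite{GPY}, Zhang \cite{Zhang} proved that $\varrho(\cH)\ge2$ for all large admissible $\cH$. Maynard \cite{Maynard}, and independently Tao, then showed that $\varrho(\cH)$ tends to infinity with $k=\#\cH$. Maynard's bound is
\begin{equation}\label{eq:MT}
\varrho(\cH)\ge(1/4+o(1))\log k .
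\end{equation}
He drew two main conclusions. The first is that $H_m=\liminf_n(p_{n+m}-p_n)$ satisfies $H_m\ll m^3e^{4m}$. The second is that a positive proportion of the $m$-element subsets of any large set of integers are Dickson sets.

Later work has increased the constant in \eqref{eq:MT} by about five per cent. After \cite{Polymath} and \cite{BI}, Stadlmann \cite{Stadlmann} obtained $H_m\ll e^{3.8075m}$. Granville, Kane, Koukoulopoulos and Lemke Oliver \cite{GKKL} showed that a bound of the shape \eqref{eq:MT} gives a proportion $e^{-(c+o(1))m^2}$ in the second conclusion, and that on its own it can give no more.

Our main result replaces the logarithm in \eqref{eq:MT} by a linear function of $k$, outside a small exceptional family of sets.

\begin{thrm}\label{thrm:Main}
For each $k\ge2$ there is a $\delta_k>0$ with the following property. If $\cA$ is any set of $r$ integers, then all but $O_k(r^{k-\delta_k})$ of the admissible $k$-element sets $\cH\subseteq\cA$ satisfy
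\[
\varrho(\cH)\ge\frac{3k}{10}.
\]
\end{thrm}

A positive proportion of the $k$-element subsets of $[1,X]$ are admissible. Hence almost all admissible sets of sizes $4$, $7$ and $11$ produce $2$, $3$ and $4$ primes respectively, infinitely often. For comparison, \cite{Polymath} needs $k=35410$ to produce three primes from every admissible set.

The theorem also has consequences for every large set.

\begin{thrm}\label{thrm:Dense}
Let $m\ge2$.
\begin{enumerate}
\item Let $\epsilon>0$. Every sufficiently large admissible set $\cA$ has a subset $\cB$ with $\#\cB\ge(3/10-\epsilon)\#\cA$ such that a proportion at least $1-\epsilon$ of the $m$-element subsets of $\cB$ are Dickson sets.
\item In any finite set of integers which is sufficiently large in terms of $m$, the proportion of $m$-element subsets which are Dickson sets is at least
\[
\Bigl(\frac{3/10+o_{m\to\infty}(1)}{e^{\gamma}\log m}\Bigr)^m .
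\]
\end{enumerate}
\end{thrm}

In a long interval the proportion of $m$-element subsets which are admissible is $e^{o(m)}(e^\gamma\log m)^{-m}$, by \cite{GKKL}. So the prime $m$-tuples conjecture holds for a proportion at least $(3/10+o(1))^m$ of admissible $m$-tuples.

These results require very long intervals. The next two concern the lengths which occur in the bound for $H_m$.

\begin{thrm}\label{thrm:Patterns}
Let $c>80/21=3.8095\ldots$, and let $m$ be sufficiently large in terms of $c$. Every admissible set with $K\ge e^{cm}$ elements contains at least $(K/(5m^2))^m$ Dickson sets of size $m$.
\end{thrm}

Take $X=e^{3.81m}$, and apply this to the admissible set formed by the primes in $(X/2,X]$. We obtain $X^{m-O(\log m)}$ Dickson sets of size $m$ and diameter at most $X$, no two of them translates of each other. There cannot be more than $X^{m-1}$. The bound for $H_m$ asserts the existence of one such set.

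\begin{thrm}\label{thrm:Alternative}
There is a $\delta>0$ for which at least one of the following holds.
\begin{enumerate}
\item For every large $X$, all but $X^{1-\delta}$ of the even numbers in $[1,X]$ are a difference of two primes in infinitely many ways.
\item We have $H_m\le e^{3.36m}$ for infinitely many $m$.
\end{enumerate}
\end{thrm}

Thus a substantial failure of the conjecture would force denser clusters of primes. Wright \cite{Wright} found an effect of this kind under the hypothesis that Siegel zeros exist.

Write $E(x;q,a)=\psi(x;q,a)-x/\varphi(q)$. The primes have \emph{level of distribution $\theta$} if
\begin{equation}\label{eq:Level}
\sum_{q\le x^\theta}\max_{(a,q)=1}|E(x;q,a)|\ll_A x(\log x)^{-A}
\end{equation}
for all $A>0$. This is the Bombieri--Vinogradov theorem when $\theta<1/2$, and Elliott and Halberstam conjectured it for all $\theta<1$.

\begin{thrm}\label{thrm:EH}
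On the Elliott--Halberstam conjecture, Theorems \ref{thrm:Main} and \ref{thrm:Dense} hold with $1/2$ in place of $3/10$.
\end{thrm}

The closest earlier work is that of Banks, Freiberg and Maynard \cite{BFM}. They split a large admissible set into blocks, and used a second moment to find primes in several different blocks. Pintz \cite{Pintz} and Merikoski \cite{Merikoski} reduced their constant $8$ to $4$ and then to $3.99$. Recently Li and Ma \cite{LiMa} combined Merikoski's result for four blocks with an averaging argument, and showed that at least a third of the even numbers are infinitely often gaps between primes. We also use blocks, and our passage from blocks to almost all tuples is of the same kind as that of Li and Ma. The earlier second moment bounds would lead to a constant of about $1/4$ in Theorem \ref{thrm:Main}. Section \ref{sctn:Idea} explains how we reach $3/10$.

We should say where our results stop. We do not lower the unconditional exponent $3.8075$ for $H_m$. Nor do we prove the conjecture for almost all admissible sets, or even that almost all admissible triples produce two primes. The parity heuristic (see \cite{Polymath}) suggests that sieve arguments cannot go past the constant $1/2$ of Theorem \ref{thrm:EH}.

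\section{A second moment without primes}\label{sctn:Idea}
Choose $n\in[N,2N]$ at random according to Maynard's sieve weights. For a block $\cB$ of shifts, let $\pi_\cB(n)$ be the number of $h\in\cB$ with $n+h$ prime. If $\cB$ is large, then $\pi_\cB$ has a large mean $M$, even when the weights use only divisors below a tiny power of $N$. We want a lower bound for the probability that $\pi_\cB>0$.

The method of \cite{BFM} bounds the second moment of $\pi_\cB$. This involves the correlation of the primes with an upper bound sieve, and so it is limited by the level of distribution of the primes.

We instead take an upper bound sieve $Y$ of level about $N^\beta$, and show that $\sum_{h\in\cB}Y(n+h)$ is concentrated near its mean. That mean is at most about $2M/\beta$. Then $\pi_\cB$ is rarely larger than $2M/\beta$, so it must be positive with probability at least about $\beta/2$.

Concentration requires only the correlation of $Y$ with itself, in which no primes appear. By factoring the linear sieve weights as in \cite{Iwaniec} and using a bound of Deshouillers and Iwaniec \cite{DI}, we estimate this correlation for every $\beta<3/5$. The exponential sums are bounded with a power saving, which pays for the congruences coming from Maynard's weights.

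Matom\"aki \cite{Matomaki} used Kloosterman sums in a related way, to bound the variance of sieve weights in short intervals. Our arrangement of the exponential sums is familiar from the dispersion method; see \cite{BFI} and \cite[Section 2]{Pascadi}. The large sieve inequalities used in \cite{Pascadi} may allow every $\beta<5/8$, but we have not checked this.

\section{Notation}
The letter $p$ always denotes a prime. The functions $\mu$, $\varphi$, $\tau$ and $\Lambda$ have their usual meanings, and $\gamma$ is Euler's constant. We write $e(t)=e^{2\pi it}$, and $u\sim U$ for $U<u\le2U$. In a fraction $\overline a/c$, the bar denotes the inverse modulo $c$.

In the sieve estimates $N$ tends to infinity while the set of shifts and all other parameters stay fixed, and implied constants may depend on these parameters. The constants in $O(\epsilon)$ and $O(\sqrt\epsilon)$ are absolute. An estimate containing $(\log N)^{-A}$ is asserted for every fixed $A>0$.

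\section{Outline of the proof}
Let $\cH$ be admissible, and let $0<\sigma\le\rho<1/2$. A \emph{profile of type $(\rho,\sigma)$} is a Riemann-integrable function $F:[0,\infty)^{\cH}\to\mathbb R$ with $\int F^2>0$ which vanishes unless $\sum_ht_h\le\rho$ and $\max_ht_h\le\sigma$. For $S\subseteq\cH$ we put
\[
J_S=\Bigl(\int F^2\Bigr)^{-1}\int\Bigl(\int F\prod_{h\in S}dt_h\Bigr)^2\prod_{h\notin S}dt_h,
\]
and we write $J_h$ for $J_{\{h\}}$. In Section \ref{sctn:Sieve} we attach to $F$ a probability measure $\bP$ on the integers $n\in[N,2N]$. Its expectation is denoted by $\bE$.

\begin{prpstn}\label{prpstn:Sieve}
Let $F$ be a profile of type $(\rho,\sigma)$.
\begin{enumerate}
\item Suppose that $\rho<1/4$, or that $\rho<21/80$ and $\sigma$ is sufficiently small in terms of $\rho$. Then $\bP(n+h\text{ is prime})=J_h+o(1)$.
\item If $\#S=s\ge1$, then
\[
\bP(n+h\text{ is prime for all }h\in S)\le\Bigl(\frac{2s}{1-2\rho}\Bigr)^sJ_S+o(1).
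\]
\item If $\#S=2$ and the primes have level of distribution $\theta>2\rho$, then this probability is at most $2J_S/(\theta-2\rho)+o(1)$.
\end{enumerate}
\end{prpstn}

The next proposition contains the main analytic input.

\begin{prpstn}\label{prpstn:Majorant}
Let $0<\beta<3/5$ and $0<\epsilon<1$. There is an $\eta=\eta(\beta,\epsilon)>0$, and for each large $N$ there are a number $\fc$ and a function $Y$, such that
\[
1\le\fc\le2/\beta+o(1),\qquad \one_{n\text{ prime}}\le Y(n)\le2^{2/\eta}\quad(N/2\le n\le3N),
\]
and the following holds. Let $F$ have type $(\rho,\sigma)$ with $\sigma<\eta$, and suppose that
\[
\text{(a) }\ \beta>1/2\text{ and }\rho<\eta,\qquad\text{or}\qquad\text{(b) }\ 2\beta+2\rho\le1-\epsilon .
\]
Then for distinct $h,h'\in\cH$ we have
\begin{align*}
|\bE\,Y(n+h)-\fc J_h|&\le\epsilon\fc J_h+o(1),\\
\bE\,Y(n+h)Y(n+h')&\le(1+\epsilon)^2\fc^2J_{\{h,h'\}}+o(1).
\end{align*}
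\end{prpstn}

We use these estimates with the following profiles.

\begin{prpstn}\label{prpstn:Profile}
Let $0<\rho<1/2$ and $0<\epsilon<1$. For all sufficiently large $K$ there are a profile in $K$ variables of type $(\rho,\rho(\log K)^{-3})$ and a number $M\ge(1-\epsilon)\rho\log K$ such that, for all $h$ and $S$,
\[
J_h\ge(1-\epsilon)M/K,\qquad J_S\le(1+\epsilon)(M/K)^{\#S}.
\]
\end{prpstn}

Suppose that $\cH$ is partitioned into blocks, which carry profiles of types $(\rho_i,\sigma_i)$. The product of these profiles has type $(\sum\rho_i,\max\sigma_i)$. If $S$ lies in one block, then $J_S$ is the same for the product as for the profile of that block.

\begin{lmm}\label{lmm:Block}
Let $F$ be such a product, satisfying the hypotheses of Propositions \ref{prpstn:Sieve}(1) and \ref{prpstn:Majorant}. Suppose that the profile of a block $\cB$ is given by Proposition \ref{prpstn:Profile}, with the same $\epsilon$ and with $M\ge2^{2/\eta}/\epsilon$. Then for large $N$
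\[
\bP(\pi_\cB>0)\ge\beta/2-O(\sqrt\epsilon).
\]
\end{lmm}
\begin{proof}
Put $Z=\sum_{h\in\cB}Y(n+h)$. Using $Y^2\le2^{2/\eta}Y$ for the diagonal terms, we get
\begin{align*}
\bE Z&\ge(1-\epsilon)^2\fc M+o(1),\\
\bE Z^2&\le(1+\epsilon)^3\fc^2M^2+2^{2/\eta}(1+\epsilon)^2\fc M+o(1).
\end{align*}
Hence $\bE(Z-\fc M)^2\le O(\epsilon)\fc^2M^2$. Since $\pi_\cB\le Z$, the Cauchy--Schwarz inequality gives
\[
(1-\epsilon)M+o(1)\le\bE\pi_\cB\le\bE\bigl(Z\one_{\pi_\cB>0}\bigr)\le\fc M\bigl(\bP(\pi_\cB>0)+O(\sqrt\epsilon)\bigr).
\]
Now use $\fc\le2/\beta+o(1)$.
\end{proof}

\begin{prpstn}\label{prpstn:Blocks}
For each $k$ there is a $K$ with the following property. If $\cB_1,\dots,\cB_k$ are disjoint sets of size $K$ whose union is admissible, then some Dickson set meets at least $3k/10$ of them. On the Elliott--Halberstam conjecture, $3k/10$ may be replaced by $k/2$.
\end{prpstn}
\begin{proof}
Take $\epsilon$ small in terms of $k$, put $\beta=3/5-\epsilon$, and let $\eta$ be given by Proposition \ref{prpstn:Majorant}. Fix $0<\rho<\min(\eta,\epsilon)$. Give each block the profile of Proposition \ref{prpstn:Profile} with parameter $\rho/k$, taking $K$ so large that $M\ge2^{2/\eta}/\epsilon$.

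By Lemma \ref{lmm:Block}, the expected number of blocks with $\pi_{\cB_i}>0$ exceeds $(3k-1)/10$. So for every large $N$ some $n\in[N,2N]$ has primes in at least $3k/10$ blocks. There are only finitely many possibilities for the set of shifts $h$ with $n+h$ prime, so one such set occurs infinitely often.

On the Elliott--Halberstam conjecture we apply Proposition \ref{prpstn:Sieve}(3) with $\theta=1-\epsilon$. This gives $\bE\pi_{\cB_i}^2\le(2+O(\epsilon))M^2$, and so
\[
\bP(\pi_{\cB_i}>0)\ge(\bE\pi_{\cB_i})^2/\bE\pi_{\cB_i}^2\ge1/2-O(\epsilon).
\]
We conclude as before.
\end{proof}

We now deduce the theorems.

\begin{proof}[Proof of Theorem \ref{thrm:Main}]
Let $K$ be as in Proposition \ref{prpstn:Blocks}, and put $\delta_k=K^{1-k}$. We use a theorem of Erd\H os \cite{Erdos}. It states that, for large $r$, any family of at least $r^{k-\delta_k}$ subsets of size $k$ of an $r$-element set contains all the transversals of some $k$ disjoint sets of size $K$.

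Call an admissible $k$-element set $\cH\subseteq\cA$ exceptional if $\varrho(\cH)<3k/10$. Fix a residue class $a_p$ for each $p\le kK$, and consider the exceptional sets which omit all these classes. Suppose that there are at least $r^{k-\delta_k}$ of them. Then they include all the transversals of some disjoint sets $\cB_1,\dots,\cB_k$ of size $K$.

The union of the $\cB_i$ has $kK$ elements and omits each class $a_p$, so it is admissible. By Proposition \ref{prpstn:Blocks}, some transversal contains a Dickson set of size at least $3k/10$. This is a contradiction. There are $O_k(1)$ choices of the classes $a_p$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Dense}]
We begin with (2), for which we may assume that $m$ is large. Let $\cA$ have $r$ elements, and put $k=\lceil m\log m\rceil$. As in \cite{Maynard}, delete the least populated class modulo each $p\le k$ in turn. This leaves a set $\cA'$ of size at least $r\prod_{p\le k}(1-1/p)$, all of whose $k$-element subsets are admissible.

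For large $r$, at least half of these subsets have $\varrho(\cH)\ge3k/10$. Choose a random $k$-element subset of $\cA'$, and then a random $m$-element subset of that. We see that the proportion of $m$-element subsets of $\cA'$ which are Dickson sets is at least $\frac12(3/10-m/k)^m$. Mertens' theorem now gives (2).

For (1) we must pass from random samples of $\cA$ to $\cA$ itself. This is a sampling principle of the kind found in \cite{GGR}, and we prove it by the entropy conditioning argument of \cite{RT}. We may assume that $\epsilon<1/5$. Let $\ell$ be large in terms of $m$ and $\epsilon$, put $k=2m\ell^2$, and let $r=\#\cA$ be large in terms of $k$.

Choose $x_1,\dots,x_k\in\cA$ independently and uniformly. Among the index sets $I$ for which the $x_i$ with $i\in I$ are distinct and form a Dickson set, choose uniformly one of maximal size. The variables $Z_i=(x_i,\one_{i\in I})$ are exchangeable. By Theorem \ref{thrm:Main}, we have $\Pr(i\in I)\ge3/10-\epsilon/4$.

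Let $u_t$ be the entropy of $Z_{t+1}$ conditional on $Z_1,\dots,Z_t$. The sequence $u_t$ is non-increasing, with $u_0\le\log r+\log2$ and $\sum_{t<k}u_t\ge k\log r$. It follows that $u_{k/2}\ge\log r-\log2$. Hence there is a $t<m\ell$ with $u_t-u_{t+m}\le2/\ell$. Put $\omega=(Z_1,\dots,Z_t)$.

Given $\omega$, compare the joint law of $Z_{t+1},\dots,Z_{t+m}$ with the product of its marginals. The expected relative entropy is $mu_t-\sum_{0\le j<m}u_{t+j}\le2m/\ell$. By Pinsker's inequality, the expected total variation distance is at most $\sqrt{m/\ell}$.

Next, the $x_i$ are independent, and $\omega$ consists of $x_1,\dots,x_t$ together with $t$ bits. So the mutual informations of $\omega$ with $x_{t+1},\dots,x_k$ have sum at most $t\log2$. They are all equal, and therefore each is at most $1/\ell$. Thus the law of $x_{t+1}$ given $\omega$ is at expected distance at most $\ell^{-1/2}$ from the uniform law.

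Define $f_\omega(x)=\min\{1,\,r\Pr(Z_{t+1}=(x,1)\mid\omega)\}$. Call a tuple in $\cA^m$ bad unless its entries are distinct and form a Dickson set, and put
\[
a_\omega=\frac1r\sum_{x\in\cA}f_\omega(x),\qquad
b_\omega=\frac1{r^m}\sum_{(y_1,\dots,y_m)\text{ bad}}\ \prod_{j=1}^mf_\omega(y_j).
\]
The truncation at $1$ loses at most the distance from uniformity, so $a_\omega$ has mean at least $3/10-\epsilon/4-\ell^{-1/2}$. The tuple $(x_{t+1},\dots,x_{t+m})$ is never bad when all its indices lie in $I$, so $b_\omega$ has mean at most $\sqrt{m/\ell}$. Hence some $\omega$ has
\[
a_\omega-\ell^{1/4}b_\omega\ge3/10-\epsilon/2 .
\]
For this $\omega$ we have $a_\omega\ge3/10-\epsilon/2$ and $b_\omega\le\ell^{-1/4}$. The set $\cB=\{x:f_\omega(x)\ge\epsilon/2\}$ therefore has at least $(3/10-\epsilon)r$ elements. The number of bad tuples in $\cB^m$ is at most $(2/\epsilon)^m\ell^{-1/4}r^m$, which is less than $\epsilon(\#\cB)^m$ for large $\ell$. This proves (1).
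\end{proof}

The same two proofs, with the second assertion of Proposition \ref{prpstn:Blocks}, give Theorem \ref{thrm:EH}.

\begin{proof}[Proof of Theorem \ref{thrm:Patterns}]
Choose $\rho\in(1/c,21/80)$ and $\epsilon\in(0,1/100)$ with $(1-\epsilon)^2\rho c>1$. Give the admissible set $\cH$ the profile of Proposition \ref{prpstn:Profile}. For large $m$, Proposition \ref{prpstn:Sieve}(1) gives $\bE\pi_\cH\ge(1-\epsilon)M+o(1)$, and we have $(1-\epsilon)M>m$.

The function equal to $\binom xm$ for $x\ge m-1$, and to $0$ otherwise, is convex. It is at least $(x/m)^m$ for $x\ge m$. Hence
\[
\bE\binom{\pi_\cH}m\ge\Bigl(\frac{(1-\epsilon)M}m\Bigr)^m+o(1).
\]
The left side is the sum, over $m$-element sets $S\subseteq\cH$, of the probability that $n+S$ consists of primes. For large $N$ only Dickson sets contribute. By Proposition \ref{prpstn:Sieve}(2), each contributes at most $(1+\epsilon)(80mM/(19K))^m+o(1)$. Letting $N\to\infty$, we find that there are at least $(K/(5m^2))^m$ of them.
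\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Alternative}]
Let $\epsilon$ be small, and put $\rho=21/80-\epsilon$ and $\beta=19/80$. Let $b$ be an integer which is large in terms of $\epsilon$, and put $\delta=\epsilon/b$. Suppose that (1) fails. Then there are arbitrarily large $X$ for which more than $X^{1-\delta}$ even $h\in[1,X]$ are such that $\{0,h\}$ is not a Dickson set. Put $W=\prod_{p\le b+1}p$. A set $\mathcal E$ of $\gg_bX^{1-\delta}$ of these $h$ lies in a single class modulo $W$.

Join $x\in[1,X]\cap W\mathbb Z$ to $x'\in[1,2X]$ when $x'-x\in\mathcal E$. This bipartite graph has $\gg_bX^{2-\delta}$ edges. By convexity, some set $\cB$ of $b$ values of $x$ has $\gg_bX^{1-b\delta}$ common neighbours. Together with $\cB$, these neighbours occupy one class modulo $2$, and at most two classes modulo each other prime factor of $W$.

Discard the neighbours which belong to $\cB$. Then, for each prime $b+1<p\le3X$ in turn, discard those in the least populated of the classes modulo $p$ which $\cB$ omits. This step retains a proportion at least $1-1/(p-b)$. We are left with a set $\cA\subseteq[1,2X]$ of size at least $X^{1-2\epsilon}$ such that $\cA\cup\cB$ is admissible and no Dickson set meets both $\cA$ and $\cB$.

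Give $\cA$ and $\cB$ the profiles of Proposition \ref{prpstn:Profile} with parameters $\rho-\epsilon$ and $\epsilon$. Since $b$ and $X$ are large, Proposition \ref{prpstn:Sieve}(1) applies, and so does Lemma \ref{lmm:Block} by way of case (b). For large $N$ we obtain
\[
\bE\pi_\cA\ge\Bigl(\frac{21}{80}-O(\epsilon)\Bigr)\log X,\qquad
\bP(\pi_\cB>0)\ge\frac{19}{160}-O(\sqrt\epsilon).
\]
Also $\pi_\cA(n)=0$ whenever $\pi_\cB(n)>0$. So some $n\in[N,2N]$ has
\[
\pi_\cA(n)\ge\Bigl(\frac{21}{80}\cdot\frac{160}{141}-O(\sqrt\epsilon)\Bigr)\log X=\Bigl(\frac{14}{47}-O(\sqrt\epsilon)\Bigr)\log X .
\]
These primes lie in an interval of length $2X$. As $47/14<3.36$, this gives (2) when $\epsilon$ is small enough.
\end{proof}

It remains to prove Propositions \ref{prpstn:Sieve}, \ref{prpstn:Majorant} and \ref{prpstn:Profile}.

\section{Sieve manipulations}\label{sctn:Sieve}
Our weights are those of \cite{Maynard}, with a longer preliminary sieve. This makes the different shifts behave independently, so that other sieve weights can be inserted at will.

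Let $K=\#\cH$ and $z=\exp(\sqrt{\log N})$. Call an integer \emph{rough} if it has no prime factor below $z$. Let $\nu_p$ be the number of classes modulo $p$ occupied by $\cH$, and put
\[
\mathfrak m=\prod_{p<z}\Bigl(1-\frac1p\Bigr),\qquad
\mathfrak s=\prod_{p<z}\Bigl(1-\frac{\nu_p}p\Bigr)\gg(\log N)^{-K},\qquad
\cL=\mathfrak m\log N .
\]
Fix a smooth function $\Phi\ge0$ supported on $[1,2]$ with $\int\Phi=1$. Let $\mathcal N$ be the set of $n$ for which every $n+h$ is rough, and write
\[
\langle f\rangle=\frac1{\mathfrak sN}\sum_{n\in\mathcal N}\Phi(n/N)f(n).
\]

A \emph{divisor sum of level $Q$} is an expression
\[
f(n)=\sum_{\mathbf d}\xi_{\mathbf d}\prod_{h\in\cH}\one_{d_h\mid n+h},
\qquad\xi_{\mathbf d}\ll(\log N)^{O(1)}\prod_h\tau(d_h)^{O(1)},
\]
in which each $d_h$ is rough and square-free and $\prod_hd_h\le Q$. We put
\[
\cM(f)=\sum_{\mathbf d}\frac{\xi_{\mathbf d}}{\prod_hd_h}.
\]
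This is the mean of $f$ in the model where the events $p\mid n+h$, for $p\ge z$ and $h\in\cH$, are independent and have probability $1/p$. A product of divisor sums of levels $Q_1$ and $Q_2$ is a divisor sum of level $Q_1Q_2$. If the two factors involve disjoint sets of events, then the mean of the product is the product of the means.

We need two results from the literature. The first is the fundamental lemma of sieve theory \cite[Fundamental Lemma 6.3]{IK}.

\begin{lmm}\label{lmm:FL}
Let $j\ge1$ and $2\le w\le Q$, and put $P(w)=\prod_{p<w}p$. There are $\omega_q^\pm\in[-1,1]$, supported on divisors $q\le Q$ of $P(w)$, such that
\[
\sum_{q\mid n}\omega_q^-\le\one_{(n,P(w))=1}\le\sum_{q\mid n}\omega_q^+ .
\]
Suppose that $g$ is multiplicative, that $0\le g(p)<1$, and that $\prod_{u\le p<v}(1-g(p))^{-1}\le B(\log v/\log u)^j$ for $2\le u<v$. Then
\[
\sum_q\omega_q^\pm g(q)=\bigl(1+O_{j,B}(e^{-\log Q/\log w})\bigr)\prod_{p<w}(1-g(p)).
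\]
\end{lmm}

The second is Stadlmann's theorem on smooth moduli \cite{Stadlmann}. It is used only for Theorems \ref{thrm:Patterns} and \ref{thrm:Alternative}.

\begin{lmm}\label{lmm:Smooth}
For each $\theta<21/40$ there is a $\delta(\theta)>0$ such that, uniformly in $a\in\mathbb Z$,
\[
\sum_{\substack{q\le x^\theta,\ (q,a)=1\\ q\mid P(x^{\delta(\theta)})}}|E(x;q,a)|\ll_{A,\theta}x(\log x)^{-A}.
\]
\end{lmm}

Apply Lemma \ref{lmm:FL} with $j=K$, $w=z$ and $Q=Q_0=\exp((\log N)^{3/4})$. Let $\Omega^\pm(n)$ be the sum of $\omega^\pm_q$ over $q\mid\prod_h(n+h)$. Then $\Omega^-\le\one_{\mathcal N}\le\Omega^+$, and
\[
\sum_{N\le n\le2N}(\Omega^+(n)-\Omega^-(n))\ll N(\log N)^{-A}.
\]
By the Cauchy--Schwarz inequality and the usual bounds for moments of $\tau$, it follows that
\begin{equation}\label{eq:Presieve}
\langle f\rangle=\frac1{\mathfrak sN}\sum_n\Phi(n/N)\Omega^+(n)f(n)+O((\log N)^{-A})
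\end{equation}
for any function $f(n)\ll(\log N)^{O(1)}\prod_h\tau(n+h)^{O(1)}$.

\begin{lmm}\label{lmm:Means}
Let $f$ be a divisor sum of level $N^\alpha$, where $\alpha<1$ is fixed.
\begin{enumerate}
\item We have $\langle f\rangle=\cM(f)+O((\log N)^{-A})$.
\item Suppose that $d_{h_0}=1$ in every term of $f$, and let $\theta>\alpha$. Assume either that the primes have level of distribution $\theta$, or that $\theta<21/40$ and all prime factors of the $d_h$ are at most $N^{\delta(\theta)/2}$. Then
\[
\langle\Lambda(n+h_0)f(n)\rangle=\cM(f)/\mathfrak m+O((\log N)^{-A}).
\]
\end{enumerate}
\end{lmm}
\begin{proof}
If two of the $d_h$ have a common factor, then the corresponding term of $f$ vanishes, because $z$ exceeds the diameter of $\cH$. Such terms contribute $O((\log N)^{O(1)}/z)$ to $\cM(f)$, so we may discard them.

We use \eqref{eq:Presieve}. Put $d=\prod_hd_h$. For given $q$ and $\mathbf d$, the variable $n$ runs over $\prod_{p\mid q}\nu_p$ classes modulo $qd$, and each class contributes $N/(qd)+O(1)$. The errors total $O(N^{\alpha+o(1)})$. Lemma \ref{lmm:FL} with $g(p)=\nu_p/p$ now gives (1).

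In (2), the classes in which $n+h_0$ is not coprime to the modulus involve only proper prime powers, and they contribute $O(N^{1/2+o(1)})$ in all. There remain $\prod_{p\mid q}(\nu_p-1)$ classes, each with main term $N/\varphi(qd)$. We have $\varphi(d)=d(1+O(z^{-1}\log N))$ and
\[
\prod_{p<z}\Bigl(1-\frac{\nu_p-1}{p-1}\Bigr)=\frac{\mathfrak s}{\mathfrak m}.
\]
So Lemma \ref{lmm:FL} gives the stated main term.

For square-free $v$, let $\mathcal R_v$ be the set of reduced classes $a$ modulo $v$ with $v\mid\prod_h(a+h-h_0)$. Let $\overline E(x;v)$ be the average of $|E(x;v,a)|$ over $a\in\mathcal R_v$. By partial summation, the error in the sum over $n$ is
\[
\ll(\log N)^{O(1)}\sup_{N/2\le x\le3N}\sum_v\tau(v)^{O(1)}\overline E(x;v),
\]
where $v=qd\le N^{\alpha+o(1)}$ runs over the moduli which occur. We have $\overline E(x;v)\ll N(\log N)/v$. By the Cauchy--Schwarz inequality it is therefore enough to show that $\sum_v\overline E(x;v)\ll N(\log N)^{-A}$.

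In the first case this is \eqref{eq:Level}. In the second, choose $a$ modulo $p$ uniformly from $\mathcal R_p$, independently for each prime dividing one of the moduli. Then $\overline E(x;v)$ is the expectation of $|E(x;v,a)|$, and Lemma \ref{lmm:Smooth} applies.
\end{proof}

We now define the measure $\bP$. In the rest of this section, $r$ and the $r_h$ run over rough square-free integers. Put
\[
\psi_r(n)=\prod_{p\mid r}\frac{1-p\one_{p\mid n}}{p-1},\qquad
T(n)=\sum_{\mathbf r}F\Bigl(\Bigl(\frac{\log r_h}{\log N}\Bigr)_{h\in\cH}\Bigr)\prod_h\psi_{r_h}(n+h),
\]
and
\[
\bE f=\langle fT^2\rangle/\langle T^2\rangle .
\]
Since $\psi_r(n)=\varphi(r)^{-1}\sum_{d\mid(r,n)}\mu(d)d$, the function $T$ is a divisor sum of level $N^\rho$.

For $S\subseteq\cH$, let $T_S$ be obtained from $T$ by replacing $\psi_{r_h}(n+h)$ with $1/\varphi(r_h)$ for each $h\in S$. Then $T_S$ does not involve the shifts in $S$. Moreover,
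\begin{equation}\label{eq:Freeze}
T(n)=T_S(n)\quad\text{if no $n+h$ with $h\in S$ has a prime factor $p\le N^\sigma$.}
\end{equation}

\begin{lmm}\label{lmm:Quadratic}
For every $S\subseteq\cH$ we have $\cM(T_S^2)=\cL^{K+\#S}(J_S+o(1))\int F^2$.
\end{lmm}
\begin{proof}
In the independent model, the factor of $\psi_r$ at $p$ has mean $0$ and mean square $1/(p-1)$. So the $\psi_r$ are orthogonal, with mean square $1/\varphi(r)$. Hence
\[
\cM(T_S^2)=\sum_{(r_h)_{h\notin S}}\frac1{\prod_{h\notin S}\varphi(r_h)}
\Biggl(\sum_{(r_h)_{h\in S}}\frac{F\bigl((\log r_h/\log N)_h\bigr)}{\prod_{h\in S}\varphi(r_h)}\Biggr)^2 .
\]
We claim that, for fixed $t>0$,
\begin{equation}\label{eq:Harmonic}
\sum_{r\le N^t}\frac1{\varphi(r)}=(t+o(1))\cL .
\end{equation}
The terms with $r\le Q_0^2$ contribute $O(\mathfrak m\log Q_0)=o(\cL)$, by Mertens' theorem. For $x\ge Q_0^2$, Lemma \ref{lmm:FL} shows that there are $(1+o(1))\mathfrak mx$ rough integers up to $x$, of which $O(x/z)$ are not square-free. Also $\varphi(r)=(1+o(1))r$. Partial summation gives \eqref{eq:Harmonic}.

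Thus the measure with mass $1/(\cL\varphi(r))$ at $\log r/\log N$ converges weakly to Lebesgue measure on bounded intervals. After expanding the square we are summing a Riemann-integrable function of $K+\#S$ variables, and the lemma follows.
\end{proof}

Since $J_\emptyset=1$, Lemma \ref{lmm:Means}(1) now shows that $\langle T^2\rangle>0$ for large $N$, and that
\begin{equation}\label{eq:Ratio}
\cM(T_S^2)/\langle T^2\rangle=\cL^{\#S}(J_S+o(1)).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prpstn:Sieve}]
For (1), we use \eqref{eq:Freeze} to replace $T$ by $T_{\{h\}}$. We then replace the indicator of the primes by $\Lambda/\log N$, at the cost of a factor $1+o(1)$ and a negligible contribution from prime powers. The result follows from Lemma \ref{lmm:Means}(2) and \eqref{eq:Ratio}.

For the other parts, fix $0<t<1/2$ and consider Selberg's weight
\[
B(n)=\sum_{r\le N^t}\psi_r(n)\Big/\sum_{r\le N^t}\frac1{\varphi(r)} .
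\]
It equals $1$ at primes greater than $N^t$. Its square has level $N^{2t}$, and $\cM(B^2)=(1+o(1))/(t\cL)$ by \eqref{eq:Harmonic}.

The probability in (2) is at most $\langle T_S^2\prod_{h\in S}B(n+h)^2\rangle/\langle T^2\rangle$. If $2st+2\rho<1$, then this is $t^{-s}J_S+o(1)$, by Lemma \ref{lmm:Means}(1) and \eqref{eq:Ratio}. For (3), write $S=\{h,h'\}$ and apply Lemma \ref{lmm:Means}(2) to $\Lambda(n+h)B(n+h')^2T_S(n)^2$. This gives the bound $t^{-1}J_S+o(1)$ if $2t+2\rho<\theta$. In each case we let $t$ approach its upper limit.
\end{proof}

\section{A majorant of level $3/5$}
In this section we prove Proposition \ref{prpstn:Majorant}. Put $\kappa=3/5-\beta$, $D=N^\beta$ and $y=N^\eta$. We take $\eta$ small in terms of $\beta$ and $\epsilon$. In particular we require $\eta<\beta/3$ and $4\sqrt\eta<\min(\epsilon,\kappa/10)$.

Let $\mathcal D$ be the set of $d=p_1\cdots p_s$, with $s\ge0$ and $\sqrt D>p_1>\dots>p_s\ge y$, such that
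\begin{equation}\label{eq:Rosser}
p_1\cdots p_{j-1}p_j^3<D\qquad\text{for all odd }j\le s .
\end{equation}
Define
\[
G(n)=\sum_{d\mid n,\ d\in\mathcal D}\mu(d),\qquad Y(n)=G(n)\one_{(n,P(y))=1}.
\]
The function $G$ is the upper bound linear sieve of level $D$ for the primes in $[y,\sqrt D)$. We use two of its standard properties \cite[Chapters 11 and 12]{FI}. It majorizes the indicator of the integers free of these primes, and
\[
\cM(G)=\sum_{d\in\mathcal D}\frac{\mu(d)}d\le(e^\gamma+o(1))\prod_{y\le p<\sqrt D}\Bigl(1-\frac1p\Bigr).
\]
Here $e^\gamma$ is the value at $2$ of the upper linear sieve function. The majorant property shows that $\cM(G)$ is at least the product on the right. So, by Mertens' theorem, the number
\[
\fc=\cL\,\cM(G)\prod_{z\le p<y}\Bigl(1-\frac1p\Bigr)
\]
lies between $2e^{-\gamma}/\beta+o(1)>1$ and $2/\beta+o(1)$.

An integer $n\le3N$ has at most $2/\eta$ prime factors $p\ge y$. Hence $0\le Y(n)\le G(n)\le2^{2/\eta}$. Clearly $Y(n)=1$ for primes $n\ge N/2$.

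To estimate the correlations of $G$ we use the following bound. It is the case $s=1$ of \cite[Theorem 12]{DI}, in the form given in \cite[Lemma 1]{BFI}.

\begin{lmm}\label{lmm:DI}
Let $g_0$ be a fixed smooth function with compact support in $(0,\infty)^2$. Let $C,U,R,N_0\ge1/2$ and $\delta>0$. For any complex numbers $B_{n,r}$ we have
\begin{multline*}
\sum_{r\sim R}\sum_{1\le n\le N_0}B_{n,r}\sum_{\substack{c,u\\(ru,c)=1}}g_0\Bigl(\frac cC,\frac uU\Bigr)e\Bigl(\frac{n\overline{ru}}c\Bigr)\\
\ll_\delta(CURN_0)^\delta\,\mathcal I\,\Bigl(\sum_{n,r}|B_{n,r}|^2\Bigr)^{1/2},
\end{multline*}
where
\[
\mathcal I^2=C(R+N_0)(C+UR)+C^2U\sqrt{(R+N_0)R}+U^2N_0R .
\]
\end{lmm}

\begin{lmm}\label{lmm:Trilinear}
Suppose that $1/2<\beta<3/5$, and fix an integer $b\ne0$. Let $q\le N^\kappa$ and $a\in\mathbb Z$. Let $\alpha_u,\alpha'_v,\lambda_c$ be bounded by $1$ in absolute value, and supported on integers coprime to $q$ with
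\[
u\le N^{\beta-1/5},\qquad v\le N^{1/5},\qquad c\le N^\beta .
\]
Then
\[
\sum_{(uv,c)=1}\alpha_u\alpha'_v\lambda_c
\Biggl(\sum_{\substack{n\equiv a\ (\mathrm{mod}\ q)\\ uv\mid n,\ c\mid n+b}}\Phi\Bigl(\frac nN\Bigr)-\frac N{quvc}\Biggr)\ll qN^{1-\kappa/2}.
\]
\end{lmm}
\begin{proof}
Let $\Sigma$ be the part of the sum with $u\sim U$, $v\sim V$ and $c\sim C$. Let $\delta>0$ be small in terms of $\kappa$. By Poisson summation, the expression in parentheses equals
\[
\frac N{quvc}\sum_{\ell\ne0}\widehat\Phi\Bigl(\frac{\ell N}{quvc}\Bigr)
e\Bigl(\frac{a\ell\,\overline{uvc}}q-\frac{b\ell\,\overline{quv}}c\Bigr).
\]
The terms with $|\ell|>L=qUVCN^{\delta-1}$ are negligible, so we may assume that $L\ge1$. Since $UC\le N^{2\beta-1/5}=N^{1-2\kappa}$, we have $L\le V$.

We separate the variables by means of the identity
\[
\frac N{quvc}\widehat\Phi\Bigl(\frac{\ell N}{quvc}\Bigr)
=\frac1v\int_0^{2N/(qUC)}\Phi\Bigl(\frac{quc\xi}N\Bigr)e\Bigl(-\frac{\ell\xi}v\Bigr)d\xi .
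\]
We also split the sum according to the class of $uc$ modulo $q$. Once this class and $\xi$ are fixed, the factor $e(a\ell\,\overline{uvc}/q-\ell\xi/v)$ depends only on $\ell$ and $v$. We take absolute values and then drop the congruence condition on $uc$. Apart from the negligible terms, this gives $\Sigma\ll N\Sigma_1/(UVC)$, where
\[
\Sigma_1=\sum_{\substack{u\sim U,\ c\sim C\\(qu,c)=1}}
\Biggl|\sum_{1\le|\ell|\le L}\ \sum_{\substack{v\sim V\\(v,c)=1}}\zeta_{\ell,v}\,e\Bigl(-\frac{b\ell\,\overline{quv}}c\Bigr)\Biggr|
\]
for some coefficients $|\zeta_{\ell,v}|\le1$.

Let $g_0\ge0$ be smooth, compactly supported in $(0,\infty)^2$, and at least $1$ on $[1,2]^2$. The Cauchy--Schwarz inequality gives
\[
\Sigma_1^2\ll UC\sum_{n,r}B_{n,r}\sum_{(ru,c)=1}g_0\Bigl(\frac cC,\frac uU\Bigr)e\Bigl(\frac{n\overline{ru}}c\Bigr),
\]
where
\[
B_{n,r}=\sum_{\substack{b(\ell_2v_1-\ell_1v_2)=n\\ qv_1v_2=r}}\zeta_{\ell_1,v_1}\overline{\zeta_{\ell_2,v_2}} .
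\]
The equation $\ell_2v_1=\ell_1v_2$ has $O(N^\delta LV)$ solutions. So the terms with $n=0$ contribute $O(N^\delta LV(UC)^2)$ to $\Sigma_1^2$.

For given $v_1$, $v_2$ and $n$, the number of pairs $(\ell_1,\ell_2)$ is $O(1+L(v_1,v_2)/V)$. By the divisor bound and $L\le V$, we get
\[
\sum_{n,r}|B_{n,r}|^2\ll N^\delta L^2\sum_{v_1,v_2\sim V}(v_1,v_2)\ll N^{2\delta}L^2V^2 .
\]
We apply Lemma \ref{lmm:DI} to the terms with $n>0$, and its complex conjugate to those with $n<0$. Here $R\asymp qV^2$ and $N_0\ll LV\ll R$, so that
\[
\mathcal I^2\ll q^2\bigl(C^2UV^2+CUV^4+U^2V^4\bigr)\ll q^2N^{3\beta+1/5}=q^2N^{2-3\kappa}.
\]
Altogether $\Sigma_1^2\ll N^{O(\delta)}UC\cdot LV(UC+\mathcal I)$. Therefore
\[
|\Sigma|^2\ll qN^{1+O(\delta)}(UC+\mathcal I)\ll q^2N^{2-3\kappa/2+O(\delta)}.
\]
Summing over the $O((\log N)^3)$ dyadic ranges completes the proof.
\end{proof}

\begin{lmm}\label{lmm:Correlation}
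Suppose that $1/2<\beta<3/5$, and let $h,h'\in\cH$ be distinct. Let $f$ be a divisor sum of level $N^{\kappa/10}$ which involves only primes less than $y$. Then
\[
\langle f(n)G(n+h)G(n+h')\rangle=\cM(f)\cM(G)^2+O((\log N)^{-A}).
\]
\end{lmm}
\begin{proof}
We first factor the coefficients of $G$, following \cite{Iwaniec}. Partition $[y,\infty)$ into intervals of the form $[x,(1+1/z)x)$. A \emph{box} is a sequence $I_1,\dots,I_s$ of distinct such intervals, in decreasing order, whose right endpoints $x_1>\dots>x_s$ satisfy the inequalities \eqref{eq:Rosser}. We say that $p_1\cdots p_s$ belongs to the box if $p_i\in I_i$ for all $i$. Such a product lies in $\mathcal D$. As $s\le1/\eta$, there are $N^{o(1)}$ boxes.

Let $\mathcal D'$ be the set of $d\in\mathcal D$ which belong to no box. For such a $d$, either two prime factors have ratio $1+O(1/z)$, or the two sides of one of the inequalities \eqref{eq:Rosser} have ratio $1+O(1/z)$. In both cases one prime factor is confined by the others to an interval $[x,(1+O(1/z))x]$ with $x\gg y$. Since $\sum_{y\le p<N}1/p\ll1$, it follows that
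\begin{equation}\label{eq:Boundary}
\sum_{d\in\mathcal D'}\frac1d\ll\frac1z .
\end{equation}

In a box we have $x_1\cdots x_{j-1}x_j^2\le D$ for every $j$; for even $j$ this follows from the inequality at $j-1$. Put $D_1=N^{\beta-1/5}$ and $D_2=N^{1/5}$. We distribute $x_1,x_2,\dots$ in turn between two products, keeping the first at most $D_1$ and the second at most $D_2$. This is always possible, since a failure at step $j$ would give $x_1\cdots x_{j-1}x_j^2>D_1D_2=D$. Thus the indicator of the integers belonging to a box is the Dirichlet convolution of two sequences with values in $\{0,1\}$, supported on $[1,D_1]$ and $[1,D_2]$. The sign $\mu(d)$ is constant on a box.

Now let $q\le N^\kappa$ have all its prime factors below $y$. We claim that, uniformly in $a$,
\begin{multline}\label{eq:Progression}
\sum_{n\equiv a\ (\mathrm{mod}\ q)}\Phi\Bigl(\frac nN\Bigr)G(n+h)G(n+h')\\
=\frac Nq\Bigl(\cM(G)^2+O\Bigl(\frac1z\Bigr)\Bigr)+O\bigl(qN^{1-\kappa/2+o(1)}\bigr).
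\end{multline}
Since $G$ is bounded, we may translate $n$ by $h$ at a cost of $O(1)$. So we may assume that the shifts are $0$ and $b=h'-h$.

Expand the first factor $G$ as a sum over $d$. By \eqref{eq:Boundary} and the boundedness of the second factor, the terms with $d\in\mathcal D'$ contribute $O(N/(qz)+D)$. For the other terms, expand the second factor as a sum over $c\in\mathcal D$. Pairs with $(d,c)>1$ do not occur, because $y>|b|$. We apply Lemma \ref{lmm:Trilinear} to each box. In the resulting main term we restore the terms with $d\in\mathcal D'$ or $(d,c)>1$, which costs $O(N/(qz))$. This proves \eqref{eq:Progression}.

Finally we use \eqref{eq:Presieve}. As in the proof of Lemma \ref{lmm:Means}(1), we can write
\[
\Omega^+(n)f(n)=\sum_i\xi_i\one_{n\equiv a_i\ (\mathrm{mod}\ q_i)},
\]
where $q_i\le N^{\kappa/10+o(1)}$, the prime factors of $q_i$ are less than $y$, and
\begin{gather*}
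\sum_i|\xi_i|\le N^{\kappa/10+o(1)},\qquad\sum_i\frac{|\xi_i|}{q_i}\ll(\log N)^{O(1)},\\
\sum_i\frac{\xi_i}{q_i}=\mathfrak s\,\cM(f)+O((\log N)^{-A}).
\end{gather*}
We apply \eqref{eq:Progression} to each term. The errors total $O(N(\log N)^{O(1)}/z+N^{1-3\kappa/10+o(1)})$, which is acceptable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Majorant}]
Apply Lemma \ref{lmm:FL} with $j=1$, $w=y$ and $Q=N^{\sqrt\eta}$, and retain only the rough moduli. This gives sums $\Theta^\pm$ of level $N^{\sqrt\eta}$, involving only primes in $[z,y)$, such that
\[
\Theta^-(n)\le\one_{(n,P(y))=1}\le\Theta^+(n)\qquad\text{for rough }n .
\]
If $\eta$ is small enough, then $\cM(\Theta^\pm)$ equals $\prod_{z\le p<y}(1-1/p)$ with a relative error of at most $\epsilon$. The sums $\Theta^\pm$ and $G$ involve disjoint sets of primes, so
\begin{equation}\label{eq:ThetaG}
|\cL\,\cM(\Theta^\pm G)-\fc|\le\epsilon\fc .
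\end{equation}

Since $\sigma<\eta$, it follows from \eqref{eq:Freeze} that $Y(n+h)T(n)^2=Y(n+h)T_{\{h\}}(n)^2$. As $G\ge0$, for $n\in\mathcal N$ this lies between the two functions
\[
(\Theta^\pm G)(n+h)\,T_{\{h\}}(n)^2 .
\]
These are divisor sums of level $N^{\beta+\sqrt\eta+2\rho}$, and the exponent is less than $1$ in both cases (a) and (b). The first estimate of the proposition now follows from Lemma \ref{lmm:Means}(1), \eqref{eq:Ratio} and \eqref{eq:ThetaG}.

In the same way, for $n\in\mathcal N$ we have
\[
Y(n+h)Y(n+h')T(n)^2\le f(n)G(n+h)G(n+h'),
\]
where
\[
f(n)=\Theta^+(n+h)\,\Theta^+(n+h')\,T_{\{h,h'\}}(n)^2 .
\]
The divisor sum $f$ has level $N^{2\sqrt\eta+2\rho}$ and involves only primes less than $y$. In case (a) this level is at most $N^{\kappa/10}$, and we use Lemma \ref{lmm:Correlation}. In case (b) the whole product has level at most $N^{1-\epsilon/2}$, and we use Lemma \ref{lmm:Means}(1). In either case
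\[
\langle f(n)G(n+h)G(n+h')\rangle=\cM(\Theta^+G)^2\cM(T_{\{h,h'\}}^2)+O((\log N)^{-A}).
\]
The second estimate follows from \eqref{eq:Ratio} and \eqref{eq:ThetaG}.
\end{proof}

\section{Choice of profile for large $K$}
We finish by proving Proposition \ref{prpstn:Profile}. The construction is a simplified form of that in \cite[Section 7]{Maynard}, expressed in the probabilistic language due to Tao. In this section $o(1)$ refers to $K\to\infty$.

Put $L=\log K$, $a=\rho/(KL)$ and $b=\rho/L^3$. Let $g(t)=c/t$ on $[a,b]$ and $g(t)=0$ elsewhere, where $c>0$ is given by $c^2=a/(1-a/b)$. Then $\int g^2=1$. Define
\[
F(t_1,\dots,t_K)=\one_{t_1+\dots+t_K\le\rho}\prod_{i=1}^Kg(t_i),\qquad M=K\Bigl(\int g\Bigr)^2 .
\]
Since $\log(b/a)=L-2\log L$, we have
\[
M=Kc^2(L-2\log L)^2=(1+o(1))\rho\log K .
\]

Let $\xi_1,\dots,\xi_K$ be independent random variables with density $g^2$. For large $K$, the mean of their sum is
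\[
Kc^2\log(b/a)=\rho\,\frac{1-2(\log L)/L}{1-L^2/K}\le\rho\Bigl(1-\frac{\log L}L\Bigr).
\]
Since $0\le\xi_i\le b$, the variance of the sum is at most $b\rho=\rho^2/L^3$. Chebyshev's inequality therefore gives
\[
\Pr(\xi_1+\dots+\xi_K\le\rho-b)=1-O(1/L).
\]
In particular $1-o(1)\le\int F^2\le1$.

Removing the condition $\sum t_i\le\rho$ can only increase the numerator of $J_S$. Hence
\[
J_S\le(1+o(1))(M/K)^{\#S}
\]
uniformly in $S$. On the other hand, if the variables other than $t_h$ have sum at most $\rho-b$, then this condition places no restriction on $t_h\in[a,b]$. Hence $J_h\ge(1-o(1))M/K$. This proves Proposition \ref{prpstn:Profile}, and with it all the theorems.

\end{document}
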